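# Graph Reachability and the Optimality of Savitch's Recursion in Small Depth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathrm{Reach}(m,k)$ be the problem of deciding whether a graph on $m$ vertices has a path of length at most $k$ from $s$ to $t$. Savitch's recursion solves it with formulas of size $m^{O(\log k)}$, and with unbounded fan-in circuits of polynomial size and depth $O(\log k)$.

We prove that both bounds are optimal for all $k\le m^{1/\log\log m}$. For an absolute constant $\varepsilon>0$, (i) every formula of depth at most $\varepsilon\log m/\log\log m$ has size $m^{\Omega(\log k)}$, and (ii) every circuit of polynomial size has depth $\Omega(\log k)$. Tight bounds were previously known for $k\le\log\log m$. Extending (ii) to any $k$ with $\log k=\omega(\log m/\log\log m)$ would separate $\mathrm{NC}^1$ from $\mathrm{NL}$. We deduce tight bounds for pointer jumping on parallel machines and for first-order logic with arbitrary built-in relations.

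## 1. Introduction

Savitch's recursion [11] finds a path by guessing its midpoint and treating the two halves in the same way. Each level of nesting thus doubles the distance that can be handled. A basic question in logic, automata theory and complexity is whether any method does substantially better.

One line of work studies models that see vertices only through equality tests. Distance $k$ requires first-order quantifier rank about $\log k$; see [15]. Tan [14] proved the analogous theorem for pebble automata reading a list of edges over an infinite alphabet: $p$ pebbles handle distance $2^p-1$, but not distance $2^{p+1}-2$. These arguments rely on the model being unable to compute with names and positions.

A second line removes this restriction. Nested quantifiers become layers of unbounded fan-in gates, wired in an arbitrary way. Here the question has been studied since the work of Ajtai [1]. It was settled for $k\le\log\log m$, where $m$ is the number of vertices [9].

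In this paper we settle it for all $k\le m^{1/\log\log m}$. Throughout this range we establish the following.

1. Polynomial-size circuits for reachability within distance $k$ have optimal depth $\Theta(\log k)$.
2. Formulas need size $m^{\Omega(\log k)}$, even if their depth may be as large as $\varepsilon\log m/\log\log m$.
3. A concurrent-read concurrent-write parallel machine with polynomially many processors needs time $\Omega(\log k)$ to follow $k$ pointers.
4. First-order logic with arbitrary built-in relations needs $\Theta(\log k)$ quantifiers.

The lower bounds hold already for disjoint unions of paths, directed or undirected. Up to the constant in the exponent, the range in (1) is the largest that can be reached without separating $\mathrm{NC}^1$ from $\mathrm{NL}$ (Remark 3.6). We do not obtain that separation.

The proof hides one complete path among random decoy paths of all shorter lengths. A subformula rarely notices a given piece of the hidden path, however long the piece is. We then follow one branch of the formula and put a pebble wherever a new piece is noticed. A formula of size $m^{c}$ can afford only $O(c)$ pebbles, and these suffice only for distance $2^{O(c)}$.

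**Related work.** Ajtai [1] showed that polynomial-size circuits need unbounded depth whenever $k$ is unbounded. The analysis of Bellantoni, Pitassi and Urquhart [3] gives depth $\Omega(\log^*k)$. Beame, Impagliazzo and Pitassi [2] obtained $\Omega(\log\log k)$ for polylogarithmic $k$. The lower bound for parity [6] gives $\Omega(\log k/\log\log m)$. To our knowledge, the best bound valid for all $k$ is $\Omega(\log k/\log\log k)$, due to Chen, Oliveira, Servedio and Tan [5]. Their size bounds remain stronger than ours at depths well below $\log k/\log\log k$.

The closest work is that of Rossman [9], who proved the formula bound $m^{\Omega(\log k)}$ for $k\le\log\log m$ and depth $\log m/(\log\log m)^{O(1)}$. His later size–depth tradeoffs [10] have the same restriction on $k$. We take three ideas from [8, 9, 10]:

- planting a subgraph in random noise and recording the parts of it on which each gate depends;
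- bounding that dependence by the switching lemma;
- multiplying the probabilities of vertex-disjoint pieces met along a branch.

Three other ingredients give the larger range. The noise consists of paths of every length. A grouping of the formula into wide layers replaces Rossman's theory of pathset complexity. Finally, dependence is measured at a resolution that grows along the branch.

Pebble automata can count modulo a constant, which small constant-depth circuits cannot. So our theorem and that of [14] concern incomparable models.

**Organization.** Section 2 recalls formulas, circuits and the switching lemma. Section 3 contains the main results and their proofs. Section 4 treats edge lists, permutations and parallel machines. Section 5 treats first-order logic.

## 2. Models of computation

We write $[n]=\{1,\dots,n\}$ and take logarithms to base $2$. Throughout,
$$\lambda(n)=\frac{\log n}{\log\log n}.$$

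### 2.1 Formulas and circuits

**Definition 2.1.** A *formula* is a rooted tree whose leaves are literals or constants, and whose inner nodes, the *gates*, are ANDs or ORs of fan-in at least $2$. Its *size* is the number of leaves. Its *depth* is the largest number of gates on a path from the root to a leaf. A *circuit* is defined likewise on a directed acyclic graph, and its size is the number of wires.

A circuit of size $S$ and depth $d$ unfolds to a formula of size at most $S^d$ and depth $d$. We also need the following standard conversion.

**Proposition 2.2.** *A formula of size $S$ and depth $d$ is equivalent to a formula of fan-in $2$, size $S$ and depth at most $\log S+d$, in which every node computes a function that has a formula of size at most $S$ and depth at most $d$.*

*Proof.* We use induction on $d$. Let the subformulas below the root have sizes $S_1,S_2,\dots$. By Kraft's inequality there is a binary tree whose $i$-th leaf has depth at most $\lceil\log(S/S_i)\rceil$. Replace the root by this tree, with all gates of the same type as the root, and convert the subformulas inductively. The depth is at most $\log S+d$. Each new gate computes the AND, or the OR, of some of the inputs of an original gate. ∎

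### 2.2 Random restrictions

A *$p$-random restriction* treats each variable independently. It leaves the variable free with probability $p$, and otherwise fixes it to a uniformly random bit. The next theorem is the only external result used in our main lower bound.

**Theorem 2.3** (Håstad's switching lemma [6]; see [7, Chapter 4] for this form). *Let $f$ be a DNF or CNF of width at most $u$. After a $p$-random restriction, $f$ has decision tree depth at least $v$ with probability at most $(5pu)^v$.*

## 3. Reachability within a given distance

The input of $\mathrm{Reach}(m,k)$ is the adjacency matrix of a graph on $m$ vertices, two of which are named $s$ and $t$. The answer is $1$ if there is a path of length at most $k$ from $s$ to $t$. We always assume $2\le k\le m$. The following upper bound is well known.

**Proposition 3.1.** *$\mathrm{Reach}(m,k)$ has a circuit of size $O(m^3\log k)$ and a formula of size at most $(2m)^{\lceil\log k\rceil}$, both of depth at most $2\lceil\log k\rceil$.*

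We recall the proof in Subsection 3.1.

For the lower bounds we use layered graphs. The vertex set is $\{0,\dots,k\}\times[n]$, and each edge leads from some layer $e-1$ to layer $e$. We call $e\in[k]$ the *position* of the edge. A *path system* is a set of such edges in which every vertex has at most one incoming and at most one outgoing edge. A path from layer $0$ to layer $k$ is *complete*.

A formula with one variable per possible edge *decides* $\mathrm{Layer}(n,k)$ if it accepts the path systems that contain a complete path and rejects the other path systems. It may behave arbitrarily on the remaining inputs.

All our lower bounds come from the next lemma.

**Lemma 3.2.** *Let $\tau$ be a sufficiently large integer, and let $c,n,k$ be integers with*
$$2\le c\le\frac{\tau}{100\log\tau},\qquad n\ge2^{50\tau},\qquad k\ge2^{17c}.$$
*Then no formula of size at most $2^{\tau c}$ and depth at most $\tau/(4\log\tau)$ decides $\mathrm{Layer}(n,k)$.*

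Its proof occupies Subsections 3.2 and 3.3. We first derive the main results.

**Corollary 3.3.** *There is $\varepsilon_0>0$ such that the following holds for all large $n$ and all $k\ge2$. Every formula of depth at most $\varepsilon_0\lambda(n)$ that decides $\mathrm{Layer}(n,k)$ has size at least $n^{\varepsilon_0\min(\log k,\lambda(n))}$. Hence every circuit of size at most $n^C$ that decides it, where $C\ge1$, has depth at least $(\varepsilon_0/C)\min(\log k,\lambda(n))$.*

*Proof.* Put
$$\tau=\Big\lfloor\frac{\log n}{50}\Big\rfloor,\qquad c=\Big\lfloor\min\Big(\frac{\log k}{17},\frac{\tau}{100\log\tau}\Big)\Big\rfloor.$$
If $c\ge2$, apply Lemma 3.2. Otherwise $k<2^{34}$, and it suffices to note that all $kn^2$ variables must occur in the formula. The statement on circuits follows by unfolding. ∎

**Theorem 3.4.** *There is $\varepsilon>0$ such that, for all large $m$ and all $2\le k\le m$, every formula of depth at most $\varepsilon\lambda(m)$ for $\mathrm{Reach}(m,k)$ has size at least*
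$$m^{\varepsilon\min(\log k,\ \lambda(m))}.$$
*This holds for directed and for undirected graphs, even if the formula is only required to be correct on disjoint unions of paths of length at most $k$.*

*Proof.* Let $n=\lfloor m^{1/3}\rfloor$ and $k'=\min(k,n)$. A path system for $\mathrm{Layer}(n,k')$, padded with isolated vertices, is an $m$-vertex graph of the stated kind. It contains a complete path if and only if some vertex of layer $0$ is joined to some vertex of layer $k'$. This remains true if directions are ignored.

Take one copy of the given formula for each of the $n^2$ choices of these two vertices as $s$ and $t$. The OR of the copies decides $\mathrm{Layer}(n,k')$. If $\varepsilon$ is small enough, Corollary 3.3 shows that the given formula has size at least $n^{\varepsilon_0\min(\log k,\lambda(n))-2}$.

This proves the theorem when $k$ exceeds an absolute constant. For smaller $k$, the size is at least $m-2$, since the formula must read the edge $(s,v)$ for every $v\ne s,t$. ∎

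Unfolding circuits gives the optimal depth.

**Theorem 3.5.** *For $C\ge1$ and large $m$, every circuit of size at most $m^C$ for $\mathrm{Reach}(m,k)$ has depth at least $(\varepsilon/C)\min(\log k,\lambda(m))$. In particular, for $k\le m^{1/\log\log m}$ the optimal depth of polynomial-size circuits is $\Theta(\log k)$.*

**Remark 3.6.** Every function in $\mathrm{NC}^1$ has unbounded fan-in circuits of polynomial size and depth $O(\lambda(m))$ [4]. So a depth lower bound of $\omega(\lambda(m))$, for any choice of $k=k(m)$, would imply $\mathrm{NL}\not\subseteq\mathrm{NC}^1$.

### 3.1 Proof of Proposition 3.1

Let $R_1(u,v)$ be the variable of the edge $(u,v)$ if $u\neq v$, and the constant $1$ otherwise. For $j\ge2$ put
$$R_j(u,v)=\bigvee_z R_{\lfloor j/2\rfloor}(u,z)\wedge R_{\lceil j/2\rceil}(z,v).$$
Then $R_k(s,t)$ is the required formula. The recursion has $\lceil\log k\rceil$ levels, with at most two values of $j$ on each. Sharing equal subformulas gives the circuit. ∎

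### 3.2 Proof of Lemma 3.2

Put
$$q=2^\tau,\qquad d=\Big\lfloor\frac{\tau}{4\log\tau}\Big\rfloor,\qquad h=10c+6,\qquad w=9h.$$
Since $c\ge2$, we have $w2^h\le2^{17c}$. By fixing the edges at all later positions to the identity matching, we may assume
$$k=w2^h.$$
For large $\tau$, the bound on $c$ gives $7cw\le\tau^2$ and
$$k^4\le q,\qquad(7cw)^{2c}\le q,\qquad38c\le\tau/2,\qquad(10\tau^2)^{d+2}\le q.\tag{1}$$

Call a Boolean function *simple* if it has a formula of size at most $q^c$ and depth at most $d$. Fixing variables preserves simplicity.

Suppose that a simple function decides $\mathrm{Layer}(n,k)$. By Proposition 2.2, it is computed by a formula $\Phi$ of fan-in $2$, size at most $q^c$ and depth at most $(c+1)\tau$, all of whose nodes compute simple functions. We identify a node with its function.

The proof consists of four claims. Claim 1 says that a simple function is unlikely to notice several random paths. Claims 2 and 3 use it to exclude two kinds of events. Claim 4 shows that one of these events must occur if $\Phi$ is correct.

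**Intervals, blocks and windows.** An *interval* is a nonempty set of consecutive positions. It is *proper* if it differs from $[k]$. The *components* of a set $A\subseteq[k]$ are its maximal intervals.

Two sets of positions are *separated* if every position of one differs by at least $2$ from every position of the other. Separated sets involve disjoint sets of layers. Distinct components of a set are separated.

For each *scale* $i\in\{0,\dots,h\}$ put $\rho_i=w2^i$. We partition $[k]$ into consecutive intervals of length $2^i$, the *$i$-blocks*. We also partition it into consecutive intervals of length $\rho_i$, the *$i$-windows*.

**The random graph.** A *random $I$-path*, for an interval $I=\{a,\dots,b\}$, is obtained by choosing an independent uniform vertex in each of the layers $a-1,\dots,b$ and joining consecutive ones.

For every proper interval $I$, draw $N=q^{20}$ independent random $I$-paths, and keep each independently with probability $1/2$. The *noise* $\Gamma$ is the union of all paths kept.

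Independently, let $\pi$ be a random $[k]$-path. For $A\subseteq[k]$, let $\pi_A$ consist of the edges of $\pi$ whose positions lie in $A$. For a node $g$ of $\Phi$ we write
$$g[A]=g(\Gamma\cup\pi_A).$$

At most $q^{21}$ paths are drawn, and any two share a vertex with probability at most $(k+1)/n\le q^{-49}$. So with probability at least $1-1/q$ they are pairwise vertex-disjoint. In that case every $\Gamma\cup\pi_A$ is a path system, and
$$\Phi[A]=1\quad\text{if and only if}\quad A=[k].\tag{2}$$

The following claim is proved in Subsection 3.3.

**Claim 1.** *Let $f$ be simple, let $1\le r\le2c$, and let $I_1,\dots,I_r$ be proper intervals, not necessarily distinct. Let $\sigma_j$ be a random $I_j$-path, with $\Gamma,\sigma_1,\dots,\sigma_r$ independent. Then the function*
$$z\in\{0,1\}^r\ \longmapsto\ f\Big(\Gamma\cup\bigcup_{j:\,z_j=1}\sigma_j\Big)$$
*depends on all $r$ variables with probability at most $2q^{-17r}$.*

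**Witnesses.** For a graph $X$ and paths $\sigma_1,\dots,\sigma_a$, define the integer
$$\Delta f(X;\sigma_1,\dots,\sigma_a)=\sum_{T\subseteq[a]}(-1)^{a-|T|}f\Big(X\cup\bigcup_{j\in T}\sigma_j\Big).$$
If it is nonzero, then the function $z\mapsto f(X\cup\bigcup_{z_j=1}\sigma_j)$ depends on all $a$ variables.

If $A$ has components $I_1,\dots,I_a$, put $\Delta_g(A)=\Delta g(\Gamma;\pi_{I_1},\dots,\pi_{I_a})$. We call $A$ a *witness* for $g$ if $\Delta_g(A)\ne0$. By Möbius inversion,
$$g[A]=\sum_{A'}\Delta_g(A'),\tag{3}$$
where $A'$ ranges over all unions of components of $A$, including the empty one.

**Claim 2.** *With probability at least $1-1/q$, every witness for every node of $\Phi$ has fewer than $c$ components.*

*Proof.* Suppose that some witness $A$ has components $I_1,\dots,I_r$ with $r\ge c$. For each node $g$, consider the real multilinear polynomial representing $z\mapsto g[\bigcup_{z_j=1}I_j]$. Its coefficients are the numbers $\Delta_g(A')$ in (3).

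The degree of this polynomial is at most $1$ at a leaf. At a gate it is at most the sum of the degrees at the two inputs. So a lowest node of degree at least $c$ has degree less than $2c$. That node has a witness with $a$ components, for some $c\le a<2c$.

There are at most $2q^c$ nodes, and at most $k^{2a}\le q^a$ sets with $a$ components. The components of such a set are proper and separated, so $\pi$ induces independent random paths on them. By Claim 1, the probability of failure is at most
$$\sum_{c\le a<2c}2q^c\cdot q^a\cdot2q^{-17a}\le1/q.\qquad∎$$

**Branches.** A node of $\Phi$ is *marked* if it is a leaf or its distance from the root is a multiple of $\tau$. The *arguments* of a marked gate are the nearest marked nodes strictly below it. A marked gate has at most $q$ arguments and is a Boolean function of them.

A *branch* is the sequence of marked nodes on a path from a leaf to the root. There are at most $q^c$ branches, and each contains at most $c+1$ gates.

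**Plans.** A *move* is a tuple $(i,g,B,I_1,\dots,I_a)$. It consists of a scale $i$, a node $g$, a *background* $B\subseteq[k]$ and $a\ge1$ *new intervals*. Its *weight* is $a$. The move puts a *pebble* on the first position of each new interval.

A *plan* is a sequence of moves that satisfies the following conditions.

- **(P1)** There is one branch such that the node of every move is an argument of a gate of that branch.
- **(P2)** The background of a move at scale $i$ is a union of $i$-blocks and has fewer than $c$ components. Each of its positions is within distance $3\rho_i$ of a pebble put by an earlier move.
- **(P3)** The new intervals of a move are proper. They are separated from each other, from the background of the move, and from the backgrounds and new intervals of all earlier moves.
- **(P4)** The total weight is at least $c$ and less than $2c$. Without the last move it is less than $c$.

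The set of plans does not depend on $\Gamma$ or $\pi$. A move *succeeds* if
$$\Delta g(\Gamma\cup\pi_B;\ \pi_{I_1},\dots,\pi_{I_a})\ne0,$$
and a plan succeeds if all its moves do.

**Claim 3.** *With probability at least $1-1/q$, no plan succeeds.*

*Proof.* The proof has three steps.

*Step 1: the number of plans.* Fix a branch and the earlier moves, and count the choices for a next move of weight $a$. There are $h+1$ scales, at most $(c+1)q$ nodes, and at most $k^{2a}$ lists of new intervals.

Fewer than $c$ pebbles have been put, so at most $7cw$ blocks are available for the background. It has fewer than $c$ components, each determined by its first and last block. By (1), there are at most $(7cw)^{2c}\le q$ backgrounds.

Since $(h+1)(c+1)\le k^2$, there are at most $k^{2a+2}q^2\le q^{3a}$ choices for the move. A total weight $b\ge c$ can be divided among the moves in at most $2^b$ ways. Hence the number of plans of weight $b$ is at most
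$$q^c\,2^b\,q^{3b}\le q^{5b}.$$

*Step 2: one move.* Fix a move $(i,g,B,I_1,\dots,I_a)$ of a plan. Define
$$\mu=\mu(\Gamma,\pi_B)=\Pr_{\sigma_1,\dots,\sigma_a}\big[\Delta g(\Gamma\cup\pi_B;\sigma_1,\dots,\sigma_a)\ne0\big],$$
where the $\sigma_j$ are fresh independent random $I_j$-paths.

Let $u=\lceil c/a\rceil$, so that $c\le au\le2c$. Condition on $\pi_B$, which is independent of $\Gamma$. The function $f(X)=g(X\cup\pi_B)$ is simple. The expectation of $\mu^u$ is the probability that $u$ independent tuples $(\sigma_1,\dots,\sigma_a)$ all give a nonzero difference. When they do, the function of Claim 1 for these $au$ paths depends on all its variables. Thus $\mathbb E[\mu^u]\le2q^{-17au}$. Markov's inequality gives
$$\Pr[\mu>q^{-6a}]\le2q^{-11au}\le2q^{-11c}.\tag{4}$$

*Step 3: one plan.* Fix a plan of weight $b$. Reveal $\Gamma$. Then, for each move in turn, reveal $\pi$ first on its background and afterwards on its new intervals.

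Consider the moment just before the new intervals of a move are revealed. The outcomes of the earlier moves and the value $\mu$ of this move are determined. By (P3), the paths $\pi_{I_j}$ are still independent and uniform. So the move succeeds with conditional probability $\mu$.

It follows that the probability that every move succeeds and satisfies $\mu\le q^{-6a}$ is at most $q^{-6b}$. A plan has at most $c$ moves. By (4), it succeeds with probability at most $q^{-6b}+2cq^{-11c}$. By Step 1, some plan succeeds with probability at most
$$\sum_{c\le b<2c}q^{5b}\big(q^{-6b}+2cq^{-11c}\big)\le3c^2q^{-c}\le1/q.\qquad∎$$

The last claim involves no probability.

**Claim 4.** *If (2) holds and every witness has fewer than $c$ components, then some plan succeeds.*

*Proof.* Restrict the function $A\mapsto g[A]$ to unions of $i$-blocks, and regard it as a function with one variable per block. Let $D_i(g)$ be the union of the blocks on which it depends. We use four facts.

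- **(a)** If $A$ is a union of $i$-blocks, then $g[A]=g[A\cap D_i(g)]$.
- **(b)** If $g$ is a marked gate, then $D_i(g)$ is contained in the union of the sets $D_i(g')$ over its arguments $g'$.
- **(c)** If $i\le i'$, then every $i'$-block in $D_{i'}(g)$ meets $D_i(g)$.
- **(d)** Every component $C$ of $D_i(g)$ meets a witness for $g$ that is a union of $i$-blocks and is contained in $D_i(g)$.

Facts (a) and (b) are immediate, and (c) follows from (a). If (d) failed for $C$, then (3) would give $g[A]=g[A\setminus C]$ for every union $A\subseteq D_i(g)$ of $i$-blocks. By (a), the function would then not depend on the blocks in $C$, a contradiction.

*Step 1: the branch.* The *level* of a node $g$ is the largest scale $i$ such that $D_i(g)$ contains $w$ consecutive $i$-blocks, or $-1$ if there is no such scale. A leaf depends on at most one position, so its level is $-1$. By (2), the root has level $h$.

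Starting at the root, repeatedly pass to an argument of maximum level. This gives a branch $g_0,\dots,g_\ell$, listed from the leaf to the root, with $\ell\le c+1$.

For a scale $i$, let $j(i)$ be the least $j$ such that $g_j$ has level at least $i$. Then $j(i)\ge1$, and all arguments of $g_{j(i)}$ have level less than $i$. Therefore
$$\text{for each argument $g$ of $g_{j(i)}$, every component of $D_i(g)$ has length less than $\rho_i$.}\tag{5}$$

The function $j(i)$ is nondecreasing. It divides the scales into at most $c+1$ *phases*, on each of which it is constant. The phase with value $j$ ends at the level of $g_j$.

*Step 2: the moves.* Go through the scales $i=0,\dots,h$ in order, making at most one move at each. Call $i$ *active* if, for some argument $g$ of $g_{j(i)}$, some position $e\in D_i(g)$ is at distance more than $3\rho_i$ from every pebble put so far. Otherwise call $i$ *quiet*, and make no move.

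At an active scale, choose such $g$ and $e$. Apply (d) to the component of $D_i(g)$ containing $e$, obtaining a witness $A$. By (5), all components of $A$ have length less than $\rho_i\le k$, so they are proper.

Call a component of $A$ *new* if it is at distance more than $2\rho_i$ from every pebble, and *old* otherwise. At least one component lies within distance $\rho_i$ of $e$, and is therefore new. Let $I_1,\dots,I_a$ be the new components. Then $1\le a<c$.

The nonzero number $\Delta_g(A)$ is a signed sum of the numbers
$$\Delta g(\Gamma\cup\pi_B;\pi_{I_1},\dots,\pi_{I_a}),$$
where $B$ ranges over the unions of old components. Choose $B$ for which this number is nonzero, and make the move $(i,g,B,I_1,\dots,I_a)$.

This move succeeds and satisfies (P1). It satisfies (P2) because every position of an old component is within distance $3\rho_i$ of a pebble.

For (P3), the new intervals are separated from each other and from $B$, since they are components of $A$. Every position used by an earlier move is within distance $3\rho_{i-1}=\frac32\rho_i$ of a pebble already put. Its distance from the new intervals thus exceeds $\rho_i/2\ge2$.

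If the total weight ever reaches $c$, then the moves up to that moment satisfy (P4) and form a successful plan. Suppose instead that the final set $P$ of pebbles has $|P|<c$. We show that this leaves too few pebbles for $h+1$ scales.

*Step 3: the length of a phase.* Let $O_i$ be the number of $i$-windows that contain a pebble of $P$. Then
$$|P|\ge O_0\ge O_1\ge\dots\ge O_h\ge0.$$
Consider a phase with value $j$ that contains a quiet scale. Let $\alpha$ be its first quiet scale and $\beta$ its last scale. We show that
$$\beta-\alpha\le O_\alpha-O_\beta+7.\tag{6}$$
We may assume $\delta=\beta-\alpha\ge2$.

Since $g_j$ has level $\beta$, the set $D_\beta(g_j)$ contains an interval $J$ made of $w$ consecutive $\beta$-blocks. By (c), each of these blocks meets $D_\alpha(g_j)$. Since $\alpha$ is quiet, (b) shows that every position of $D_\alpha(g_j)$ is within distance $3\rho_\alpha$ of $P$. So every position of $J$ is within distance
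$$R=3\rho_\alpha+2^\beta\le\rho_\beta$$
of $P$.

Let $\nu$ be the number of $\alpha$-windows that contain a pebble within distance $R$ of $J$. Extended by $R$ on both sides, these windows cover $J$. Since $w=9h$ and $2^\delta/9\ge\delta-3$,
$$\nu\ \ge\ \frac{\rho_\beta}{\rho_\alpha+2R}\ =\ \frac1{7\cdot2^{-\delta}+2/w}\ \ge\ \frac{\min(2^\delta,w)}9\ \ge\ \delta-3.$$

The pebbles in question lie among at most $3\rho_\beta$ consecutive positions. So the $\nu$ windows lie inside at most four $\beta$-windows. Every other occupied $\beta$-window contains an occupied $\alpha$-window. Hence $O_\alpha-O_\beta\ge\nu-4$, which proves (6).

*Step 4: the number of scales.* Every scale is active or lies in one of the ranges $[\alpha,\beta]$ of Step 3. There are at most $|P|$ active scales, since each puts a new pebble. There are at most $c+1$ ranges. They are disjoint, so the differences $O_\alpha-O_\beta$ add up to at most $|P|$. By (6),
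$$h+1\ \le\ |P|+|P|+8(c+1)\ \le\ 10c+6\ =\ h.$$
This contradiction proves Claim 4. ∎

With probability at least $1-3/q>0$, statement (2) and the conclusions of Claims 2 and 3 hold together. This contradicts Claim 4, and Lemma 3.2 follows. ∎

### 3.3 Proof of Claim 1

Form a *pool* consisting of all paths drawn in the definition of $\Gamma$, whether kept or not, together with $\sigma_1,\dots,\sigma_r$. Give each member of the pool its own Boolean variable. The variables of $\sigma_1,\dots,\sigma_r$ are called *special*.

In a formula of size at most $q^c$ and depth at most $d$ for $f$, replace every edge variable by the OR of the variables of the pool members containing that edge. Replace a negated edge variable by the corresponding AND of negations. The resulting formula $F$ has depth at most $d+1$ and at most $2q^c$ gates. It computes the value of $f$ on the union of the selected paths.

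*Step 1: a restriction leaves few relevant variables.* Fix the pool. Apply $d+1$ successive random restrictions, each with parameter $1/(10\tau^2)$.

If the inputs of a gate have decision trees of depth at most $\tau^2$, then the gate is a DNF or CNF of width at most $\tau^2$. By Theorem 2.3, after the next restriction it has such a decision tree itself, except with probability $2^{-\tau^2}=q^{-\tau}$. By induction on the height of the gates, $F$ has decision tree depth at most $\tau^2$ after these restrictions, except with probability $2q^{c-\tau}$.

Apply one more restriction, with parameter $1/(5\tau^2q)$. By Theorem 2.3, the decision tree depth falls below $\tau$, except with probability $q^{-\tau}$. The function then depends on at most $2^\tau=q$ variables.

Together these restrictions form a $p$-random restriction, and $p\ge q^{-2}$ by (1). Let $V$ be the set of variables on which $F$ depends after it. We have shown that
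$$\Pr[\,|V|>q\,]\le(2q^c+1)q^{-\tau}\le q^{-\tau/2}.\tag{7}$$

*Step 2: the special variables are rarely all relevant.* Now let the pool be random as well, and let $E$ be the event that all $r$ special variables belong to $V$.

For each interval $I$, the $I$-paths in the pool are independent and identically distributed, and there are at least $N$ of them. The restriction treats their variables alike. So the distribution of $V$ is invariant under permuting the variables that belong to any one interval.

Conditioned on how many elements of $V$ belong to each interval, $V$ is therefore a union of independent uniformly random subsets of these sizes. If the sizes are all at most $q$, then $E$ has conditional probability at most $(q/N)^r=q^{-19r}$. By (7), and since $19r\le38c\le\tau/2$,
$$\Pr[E]\le q^{-19r}+q^{-\tau/2}\le2q^{-19r}.\tag{8}$$

*Step 3: conclusion.* Let $\theta$ be the probability in Claim 1. With probability $p^r$, the restriction leaves all special variables free. Condition on this event, and assign uniform random bits to the other free variables.

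The non-special variables are now independent uniform bits, independent of the pool. The paths they select thus form a copy of $\Gamma$ that is independent of $\sigma_1,\dots,\sigma_r$. With probability $\theta$, the remaining function depends on all special variables, and in that case $E$ holds.

Hence $p^r\theta\le\Pr[E]$. By (8) and $p\ge q^{-2}$, we obtain $\theta\le2q^{-17r}$. ∎

## 4. Edge lists, permutations and parallel machines

The depth bound does not rely on the graph being given by its adjacency matrix. Following [14], read a word $a_1b_1\cdots a_mb_m$ as the graph with edges $(a_i,b_i)$. The word belongs to $\mathcal R_k$ if this graph has a path of length at most $k$ from $a_1$ to $b_m$. We write the symbols in binary, so that a circuit may compute with them freely.

**Theorem 4.1.** *Let $2\le k\le m^{1/\log\log m}$. Polynomial-size circuits need depth $\Omega(\log k)$ for each of the following problems.*

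1. *Given a word of $2m$ symbols of $\lceil\log m\rceil$ bits each, decide whether it belongs to $\mathcal R_k$.*
2. *Given the table of a permutation $f$ of $[m]$ and a point $x$, compute $f^k(x)$.*

*Proof.* We may assume that $m$ is large and $k\ge4$. Put $n=\lfloor\sqrt m\rfloor$, so that $\log k=O(\lambda(n))$. We give reductions of constant depth and polynomial size, after which Corollary 3.3 applies.

For (1), take a path system for $\mathrm{Layer}(n,k-2)$, a vertex $a$ of its first layer and a vertex $b$ of its last layer. Give distinct nonzero names to its vertices and to two further vertices $s$ and $t$. List the following pairs in order:

- the pair $(s,a)$;
- for every vertex $v$ of the layered graph, the pair $(v,v')$, where $v'$ is the successor of $v$, or $0$ if there is none;
- enough pairs $(0,0)$ to make the total number of pairs $m$;
- the pair $(b,t)$.

Each bit of this word is a constant or an OR of edge variables. The word belongs to $\mathcal R_k$ exactly when a path leads from $a$ to $b$. It remains to take the OR over all $a$ and $b$.

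For (2), take a path system for $\mathrm{Layer}(n,k)$ and two copies $v^+,v^-$ of each vertex. Let $f(v^+)=u^+$ if $u$ is the successor of $v$, and $f(v^+)=v^-$ if $v$ has no successor. Let $f(v^-)=u^-$ if $u$ is the predecessor of $v$, and $f(v^-)=v^+$ if $v$ has no predecessor.

Then $f$ is a permutation, with one cycle for each maximal path. Pad it with fixed points. Its table is computable in constant depth. A complete path exists if and only if $f^k(a^+)$ lies in layer $k$ for some $a$ in layer $0$. ∎

Stockmeyer and Vishkin [13] showed that a concurrent-read concurrent-write parallel random access machine with polynomially many processors, running in polynomially bounded time $T$, is simulated by unbounded fan-in circuits of polynomial size and depth $O(T)$. So pointer jumping is optimal in their model.

**Corollary 4.2.** *For $2\le k\le m^{1/\log\log m}$, such a machine needs time $\Omega(\log k)$ to compute $f^k(x)$. It also needs time $\Omega(\log k)$ to decide whether two vertices are connected in an undirected $m$-vertex graph whose components have diameter at most $k$.*

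## 5. First-order logic with built-in relations

We consider first-order sentences over an edge relation $E$, constants $s$ and $t$, and any number of *built-in* relations. These have a fixed but arbitrary interpretation on the domain $[m]$, such as order, addition or multiplication. Both the sentence and the built-in relations may depend on $m$ and $k$. The connectives are $\wedge$, $\vee$, $\neg$ and $\to$.

In this setting every graph property has quantifier rank $2$, since built-in relations can name all vertices. We therefore count occurrences of quantifiers.

**Theorem 5.1.** *For $2\le k\le m^{1/\log\log m}$, the least number of quantifiers in a sentence with built-in relations that defines $\mathrm{Reach}(m,k)$ is $\Theta(\log k)$.*

*Proof.* The upper bound is the construction of Stockmeyer and Meyer [12], and needs no built-in relations. Let $\psi_1(u,v)$ be $u=v\vee E(u,v)$, and put
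$$\psi_{2j}(u,v)=\exists z\,\forall x\,\forall y\,\Big(\big((x=u\wedge y=z)\vee(x=z\wedge y=v)\big)\to\psi_j(x,y)\Big),$$
$$\psi_{2j+1}(u,v)=\exists z\,\big(\psi_1(u,z)\wedge\psi_{2j}(z,v)\big).$$
Then $\psi_k(s,t)$ defines $\mathrm{Reach}(m,k)$ with at most $4\log k$ quantifiers.

For the lower bound, take a defining sentence with $r$ quantifiers and put it in prenex form. Clearly $r\ge1$. If $r+2>\varepsilon\lambda(m)$, we are done, because $\log k\le\lambda(m)$.

Otherwise expand each quantifier into a gate of fan-in $m$. Under any assignment to the $r$ variables, the built-in atoms become constants. The quantifier-free part is then a function of at most $(r+2)^2$ edge variables, which we write as a DNF. The resulting formula has depth at most $r+2$ and size at most
$$m^r\,(r+2)^2\,2^{(r+2)^2}=m^{O(r)}.$$
Theorem 3.4 gives $r=\Omega(\log k)$. ∎

## References

1. M. Ajtai. First-order definability on finite structures. *Annals of Pure and Applied Logic* 45, 1989.
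2. P. Beame, R. Impagliazzo and T. Pitassi. Improved depth lower bounds for small distance connectivity. *Computational Complexity* 7, 1998.
3. S. Bellantoni, T. Pitassi and A. Urquhart. Approximation and small-depth Frege proofs. *SIAM Journal on Computing* 21, 1992.
4. A. K. Chandra, L. Stockmeyer and U. Vishkin. Constant depth reducibility. *SIAM Journal on Computing* 13, 1984.
5. X. Chen, I. C. Oliveira, R. A. Servedio and L.-Y. Tan. Near-optimal small-depth lower bounds for small distance connectivity. *STOC*, 2016.
6. J. Håstad. Almost optimal lower bounds for small depth circuits. *STOC*, 1986.
7. R. O'Donnell. *Analysis of Boolean Functions*. Cambridge University Press, 2014.
8. B. Rossman. On the constant-depth complexity of $k$-clique. *STOC*, 2008.
9. B. Rossman. Formulas versus circuits for small distance connectivity. *SIAM Journal on Computing* 47, 2018. Preliminary version in *STOC*, 2014.
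10. B. Rossman. Formula size-depth tradeoffs for iterated sub-permutation matrix multiplication. *STOC*, 2024.
11. W. J. Savitch. Relationships between nondeterministic and deterministic tape complexities. *Journal of Computer and System Sciences* 4, 1970.
12. L. Stockmeyer and A. R. Meyer. Word problems requiring exponential time. *STOC*, 1973.
13. L. Stockmeyer and U. Vishkin. Simulation of parallel random access machines by circuits. *SIAM Journal on Computing* 13, 1984.
14. T. Tan. Graph reachability and pebble automata over infinite alphabets. arXiv:1110.2776, 2011. Preliminary version in *LICS*, 2009.
15. G. Turán. On the definability of properties of finite graphs. *Discrete Mathematics* 49, 1984.
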